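\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\mc}{\mathcal}
\newcommand{\fr}{\mathfrak}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\Sl}{\mathsf{SL}}
\DeclareMathOperator{\Mat}{\mathsf{M}}
\DeclareMathOperator{\Hom}{\mathsf{Hom}}
\DeclareMathOperator{\Hess}{\mathsf{Hess}}
\DeclareMathOperator{\grad}{\mathsf{grad}}
\DeclareMathOperator{\nul}{\mathsf{nul}}
\DeclareMathOperator{\Tr}{\mathsf{Tr}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{rem}[theorem]{Remark}

\title[Quasihomogeneous metrics on compact manifolds]{Quasihomogeneous pseudo-Riemannian metrics on compact manifolds}
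\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By Gromov's open-dense orbit theorem, a dense orbit of the pseudogroup of local isometries of a pseudo-Riemannian manifold is open. We show that this orbit need not be the whole manifold, even if the manifold is compact and the metric is real analytic. Examples exist in every signature $(p,q)$ with $\min(p,q)\geq 81$ and $p+q\geq 180$. The proof has two parts. We first construct a torsion-free connection with a parallel volume form and the same behaviour on a compact $6$-manifold. We then pass from connections to metrics by a functorial construction, which is based on the pairing between the tangent and the cotangent bundle and preserves compactness.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

This article concerns the size of the open set in Gromov's \textsf{open-dense orbit theorem} \cite{Gr}. The theorem applies to rigid geometric structures of algebraic type, such as pseudo-Riemannian metrics and affine connections. It says that if the pseudogroup of local automorphisms has a dense orbit, then this orbit is open. The structure is therefore locally homogeneous on a dense open set. For global applications one needs to know whether this set is the whole manifold, a question which goes back to D'Ambra and Gromov \cite[Section 7.3]{DAG}. When it is not, the structure is called \textsf{quasihomogeneous}; see \cite{Du3} for a survey.

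A Riemannian metric is never quasihomogeneous. In indefinite signature it is easy to write down non-compact examples (Example \ref{noncompact}), so the problem is whether a \emph{compact} manifold can carry a quasihomogeneous metric. The published results known to us all exclude this under additional hypotheses. Dumitrescu \cite{Du2} excluded it for analytic Lorentz metrics on compact $3$-manifolds, and Dumitrescu and Melnick \cite{DM} showed that compactness is not needed there. Frances \cite{Fr2} gave several further criteria. In particular, he proved that a smooth closed Lorentz $3$-manifold is locally homogeneous if its isometry group has a dense orbit. Passing from a dense open set to the whole manifold is also a step in the work of Benoist, Foulon and Labourie on contact Anosov flows \cite{BFL}, and in that of Dumitrescu on holomorphic metrics on threefolds \cite{Du1}. On the other hand, Dumitrescu and Guillot \cite{DG} discovered quasihomogeneous analytic \emph{connections} on the $2$-torus. There are no such metrics on surfaces, since the Gauss curvature would be constant.

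Our main result, Theorem \ref{main}, solves the problem: \emph{compact manifolds with quasihomogeneous real analytic pseudo-Riemannian metrics exist}. They occur in every signature $(p,q)$ with $\min(p,q)\geq 81$ and $p+q\geq 180$. The dense orbit is connected, and its complement consists of two disjoint compact submanifolds of codimension two. We do not expect the numerical bounds to be optimal.

The method is taken from the work of Chrysikos, Gregorovi\v{c} and Winther \cite[Section 5]{CGW}. There the pairing on $U\times U^*$ supplies the non-degenerate form which a quaternionic vector space $U$ lacks. This is carried over to manifolds through the cotangent bundle with a connection, and as a functor through the bundle of Weyl structures studied by \v{C}ap and Mettler \cite{CM}. Local automorphisms thus lift from a flexible geometry to a more restrictive one. For metrics, the counterpart of the cotangent construction is the Riemann extension of Patterson and Walker \cite{PW}. All these total spaces are non-compact. In Section \ref{doubling} we give a version with compact fibres, which assigns a pseudo-Riemannian manifold to every connection with a parallel volume form (Theorem \ref{functor}). It uses $n+1$ copies of the pairing, where $n$ is the dimension of the base, together with lattices coming from division algebras of degrees $n$ and $n+1$.

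The second contribution is the geometry to which this functor is applied. In Section \ref{equi} we construct a quasihomogeneous connection with a parallel volume form on a $T^3$-bundle over $S^2\times S^1$ (Theorem \ref{sixdim}). The idea of gluing charts by a birational map which is compatible with a non-unimodular group is borrowed from \cite{DG}. To preserve a volume form we use a singular set of codimension two. To make the connection regular along this set, we twist the torus fibres by a function with a pole of high order. The Christoffel symbols are then explicit polynomials in both charts.

Our results concern local isometries, as in Gromov's theorem. We do not answer the question under the stronger hypothesis that the group of \emph{global} isometries has a dense orbit. This and other problems are discussed in Section \ref{open}. An appendix contains the facts about lattices that we need.

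\section{Quasihomogeneous structures and the nullity of the curvature}\label{basics}

\subsection{Basics on local homogeneity}
All manifolds are connected, Hausdorff and without boundary, and all geometric objects are real analytic. Products of $1$-forms are symmetric, that is, $ab=\frac12(a\otimes b+b\otimes a)$. Our sign convention for the curvature is $R(Y,Y')=[\nabla_Y,\nabla_{Y'}]-\nabla_{[Y,Y']}$. We use the following terminology.\\
$\bullet$ \ An \textsf{equiaffine structure} is a pair $(\nabla,\nu)$, where $\nabla$ is a torsion-free connection and $\nu$ is a volume form with $\nabla\nu=0$.\\
$\bullet$ \ A \textsf{local automorphism} of a metric, or of an equiaffine structure, is a diffeomorphism between two open subsets which preserves it. For metrics we speak of \textsf{local isometries}.\\
$\bullet$ \ Two points lie in the same \textsf{orbit} if some local automorphism maps one to the other. The structure is \textsf{locally homogeneous} if there is only one orbit.

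\begin{defi}
A pseudo-Riemannian metric or an equiaffine structure on a manifold $M$ is \textsf{quasihomogeneous} if it has a dense open orbit different from $M$. The complement of this orbit is the \textsf{singular set}.
\end{defi}

In \cite{DG,DM} one only asks for local homogeneity on some non-empty open set but not everywhere. Our examples satisfy both definitions.

\subsection{The role of the nullity}
The \textsf{nullity} of a pseudo-Riemannian manifold $(X,g)$ at a point $o$ is
\[
\nul_g(o):=\dim\{W\in T_oX : R(W,\cdot)=0\}\,.
\]
It is constant on orbits, and each set $\{\nul_g\geq d\}$ is closed. We will distinguish orbits by the following computation for metrics of Brinkmann (pp-wave) type.

\begin{lem}\label{nullity}
Let $H$ be a function on $(X,g)$, and consider the metric
\[
g_H:=g+2\,\dd u\,\dd v+H\,\dd u^2
\]
on $X\times\R^2$. Then the following holds at a point $(o,u,v)$.\\
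\textsf{1)} If $\Hess_oH=0$, then $\nul_{g_H}(o,u,v)=\nul_g(o)+2$.\\
\textsf{2)} If $\Hess_oH\neq0$, then $\nul_{g_H}(o,u,v)\leq\nul_g(o)+1$.
\end{lem}
\begin{proof}
Let $Y,Y',Y''$ be vector fields on $X$, and let $\nabla$ and $\nabla'$ be the Levi-Civita connections of $g$ and $g_H$. By the Koszul formula $\partial_v$ is parallel, and
\[
\nabla'_YY'=\nabla_YY'\,,\quad \nabla'_Y\partial_u=\nabla'_{\partial_u}Y=\tfrac12\dd H(Y)\partial_v\,,\quad \nabla'_{\partial_u}\partial_u=-\tfrac12\grad H\,.
\]
Hence the curvature $R'$ of $g_H$ vanishes if one argument is $\partial_v$, and
\begin{align*}
R'(Y,Y')Y''&=R(Y,Y')Y''\,, & R'(Y,Y')\partial_u&=0\,,\\
R'(Y,\partial_u)Y'&=\tfrac12\Hess H(Y,Y')\,\partial_v\,, & R'(Y,\partial_u)\partial_u&=-\tfrac12\nabla_Y\grad H\,.
\end{align*}
So a vector $W=Y+c\,\partial_u+c'\partial_v$ satisfies $R'(W,\cdot)=0$ if and only if
\[
R(Y,\cdot)=0\,,\qquad \Hess H(Y,\cdot)=0\,,\qquad c\Hess H=0\,.
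\]
Both assertions follow.
\end{proof}

\begin{example}\label{noncompact}
The metric $2\,\dd x\,\dd y+2\,\dd u\,\dd v+x^4\dd u^2$ on $\R^4$ is preserved by the maps
\[
(x,y,u,v)\longmapsto(cx,\ c^{-1}y+b_1,\ c^{-2}u+b_2,\ c^2v+b_3)\,,\qquad c\neq0\,.
\]
They act transitively on $\{x\neq0\}$. By Lemma \ref{nullity} the metric is quasihomogeneous, with singular set $\{x=0\}$. However, these maps also preserve the vector field $x\partial_x$, which has divergence $1$. By the divergence theorem, they cannot be used to glue open subsets of $\R^4$ into a compact manifold. The construction in the next section is designed to avoid this obstruction.
\end{example}

\section{Equiaffine structures via birational gluing}\label{equi}

\subsection{A torus bundle over $S^2\times S^1$}\label{manifold}
Let $V=\C\times\R\times\C\times\R$, with coordinates $(x,y,t,s)$ and standard volume form $\nu$. On the open subset $V^\circ=\{x\neq0\}$ we set
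\[
k:=x^{-1}\bar x^{-1}\,,\qquad h:=x^{-3}\bar x^{-2}\,,\qquad \psi(x,y,t,s):=(x,\ y-k,\ t-h,\ s)\,.
\]
Let $G$ be the group of affine transformations
\begin{equation}\label{group}
(x,y,t,s)\longmapsto\big(cx,\ |c|^{-2}y+b_1,\ c^{-3}\bar c^{-2}t+b_2,\ |c|^{10}s+b_3\big)\,,
\end{equation}
where $c\in\C^*$, $b_1,b_3\in\R$ and $b_2\in\C$. The real Jacobian of \eqref{group} is $|c|^{2-2-10+10}=1$. Thus $G$ preserves $\nu$, and so does $\psi$. Moreover, $G$ acts simply transitively on $V^\circ$ and commutes with $\psi$.

Consider the open subsets
\[
\Omega_0:=\{y>0\,,\ |x|^2y<1\}\,,\qquad \Omega_1:=\{y<0\,,\ |x|^2y>-1\}
\]
of $V$. Since $\psi$ decreases $|x|^2y$ by $1$, it maps $\Omega_0\cap V^\circ$ onto $\Omega_1\cap V^\circ$. Let $\widetilde N$ be the result of gluing $\Omega_0$ and $\Omega_1$ by this map. We denote the coordinates on $\Omega_j\subset\widetilde N$ by $(x,y_j,t_j,s)$. On the overlap $\widetilde N^\circ=\{x\neq0\}$ we then have
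\begin{equation}\label{transition}
y_1=y_0-k\,,\qquad t_1=t_0-h\,.
\end{equation}
The function $x$ and the form $\nu$ are globally defined on $\widetilde N$. The elements of $G$ with $b_1=0$ preserve $\Omega_0$ and $\Omega_1$, so they act on $\widetilde N$. The other elements act only locally.

To obtain a compact quotient we use a lattice of the kind underlying Inoue surfaces \cite{In}. Let $\lambda>1$ be the real root of $z^3-z-1$, and let $\beta$ be a non-real root, so that $\lambda|\beta|^2=1$. The vectors $(\beta^i,\lambda^i)$, $i=0,1,2$, span a lattice $\Lambda\subset\C\times\R$. The map $(t,s)\mapsto(\beta t,\lambda s)$ sends $\Lambda$ onto itself. Let $\mu\in\C^*$ be the solution of $\mu^{-3}\bar\mu^{-2}=\beta$. Then $|\mu|^{10}=\lambda$, and
\[
\gamma(x,y,t,s):=(\mu x,\ |\mu|^{-2}y,\ \beta t,\ \lambda s)
\]
is an element of $G$. We let $\Lambda$ act by translations in $(t,s)$, and define
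\[
\widehat N:=\widetilde N/\Lambda\,,\qquad N:=\widehat N/\langle\gamma\rangle\,.
\]

\begin{prop}\label{compact}
The space $\widehat N$ is a manifold, on which $\langle\gamma\rangle$ acts freely and properly. The quotient $N$ is a $T^3$-bundle over $S^2\times S^1$, and in particular it is compact. The equation $x=0$ defines the union $S\subset N$ of two disjoint compact submanifolds of codimension two.
\end{prop}
\begin{proof}
Define functions $\xi$ and $r$ by
\[
\begin{array}{lll}
\xi=|x|^2y_0\,,& r=y_0(1-\xi)&\text{on }\Omega_0\,,\\[2pt]
\xi=1+|x|^2y_1\,,& r=-y_1\xi&\text{on }\Omega_1\,.
\end{array}
\]
The two expressions for $\xi$ agree by \eqref{transition}. In both charts $r>0$ and $r|x|^2=\xi(1-\xi)$, so the two expressions for $r$ agree as well. Realize the sphere as $S^2=\{(w,\xi)\in\C\times\R:|w|^2=\xi(1-\xi)\}$. We obtain a map
\[
\varpi:=(\sqrt r\,x,\ \xi,\ r):\widetilde N\longrightarrow S^2\times\R_{>0}\,.
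\]
The chart $\Omega_0$ is the preimage of $\{\xi\neq1\}$, and $\Omega_1$ is the preimage of $\{\xi\neq0\}$. Over these two sets, the map $(x,y_j)\mapsto(w,\xi,r)$ is a diffeomorphism, with inverse
\[
x=\frac{w}{\sqrt r}\,,\qquad y_0=\frac{r}{1-\xi}\,,\qquad y_1=-\frac r\xi\,.
\]
Hence $\varpi$ is a fibre bundle with fibre $\C\times\R$, trivialized by $(t_j,s)$, whose transition maps are translations. It follows that $\widetilde N$ is Hausdorff and that $\widehat N$ is a $T^3$-bundle over $S^2\times\R_{>0}$.

The map $\gamma$ covers $(w,\xi,r)\mapsto(\mu w/|\mu|,\ \xi,\ |\mu|^{-2}r)$. Since $|\mu|>1$, this generates a free and proper action. Its quotient is the mapping torus of a rotation of $S^2$, which is $S^2\times S^1$. Finally, $\{x=0\}$ is the preimage of the two poles of $S^2$.
\end{proof}

\subsection{Invariant tensors}
We identify $\widetilde N^\circ$ with an open subset of $V^\circ$ through the chart $\Omega_0$. A tensor on $\widetilde N^\circ$ is called \textsf{invariant} if it is the restriction of a $G$-invariant tensor on $V^\circ$, and the same applies to connections. Since $G$ commutes with $\psi$, the chart $\Omega_1$ gives the same notion. The complex-valued $1$-forms
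\[
\alpha:=x^{-1}\dd x\,,\qquad \tau_0:=h^{-1}\dd t_0\,,\qquad \tau_1:=h^{-1}\dd t_1
\]
are invariant. By \eqref{transition} they satisfy
\begin{equation}\label{tau}
\tau_1-\tau_0=3\alpha+2\bar\alpha\,.
\end{equation}
Solving for $\alpha$, we get
\begin{equation}\label{split}
\alpha=a_0+a_1\,,\qquad a_0:=\tfrac15(2\bar\tau_0-3\tau_0)\,,\qquad a_1:=\tfrac15(3\tau_1-2\bar\tau_1)\,.
\end{equation}
This decomposition is the reason for introducing the coordinate $t$. The form $\alpha$ has a pole along $\{x=0\}$ in both charts, whereas $a_j$ vanishes there to order five in the chart $\Omega_j$.

For integers $l,m$ and complex-valued $1$-forms $a,b$, put
\[
Q_{l,m}(a,b):=(la+m\bar a)(lb+m\bar b)+l\,ab+m\,\bar a\bar b\,.
\]
This expression is symmetric and $\R$-bilinear in $(a,b)$, and it is real if $l=m$. We define three invariant symmetric $2$-tensors by
\[
C:=2Q_{3,2}(a_0,a_1)\,,\qquad B:=\tfrac15(3C-2\bar C)\,,\qquad D:=2Q_{1,1}(a_0,a_1)-B-\bar B\,.
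\]
Note that $D$ is real and that
\begin{equation}\label{BC}
3B+2\bar B=2Q_{3,2}(a_0,a_1)\,.
\end{equation}

Fix $j\in\{0,1\}$. Let $\mc P_d$ be the space of tensors whose components in the chart $\Omega_j$ are polynomials in $x,\bar x$ without terms of degree less than $d$.

\begin{lem}\label{orders}
In the chart $\Omega_j$, the tensors
\[
xB\,,\qquad kD\,,\qquad k\,Q_{1,1}(a_j,a_j)\,,\qquad h\,Q_{3,2}(a_j,a_j)
\]
belong to $\mc P_2$.
\end{lem}
\begin{proof}
We have $\tau_j=|x|^4x\,\dd t_j$ and $\alpha=|x|^{-2}\bar x\,\dd x$. Since $a_{1-j}=\alpha-a_j$, this gives
\[
a_j,\ \bar a_j\in|x|^4\mc P_1\,,\qquad a_{1-j},\ \bar a_{1-j}\in|x|^{-2}\mc P_1\,.
\]
The tensors $B$ and $D$ are constant linear combinations of products with one factor from each of these two pairs. Hence $B,D\in|x|^2\mc P_2$. Similarly, $Q_{l,m}(a_j,a_j)\in|x|^8\mc P_2$. The claim follows from $k=|x|^{-2}$ and $h=|x|^{-6}\bar x$.
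\end{proof}

\subsection{The invariant connection}
A torsion-free connection on a coordinate domain amounts to an arbitrary choice of the symmetric tensors $\nabla\dd z^i=-\sum\Gamma^i_{lm}\dd z^l\dd z^m$, one for each real coordinate $z^i$. We extend it complex linearly to complex-valued tensors. Define a torsion-free connection on $\widetilde N^\circ$ by
\begin{equation}\label{conn0}
\begin{aligned}
\nabla\dd x&=xB\,,&\qquad\nabla\dd y_0&=k\,Q_{1,1}(a_0,a_0)\,,\\
\nabla\dd s&=0\,,&\nabla\dd t_0&=h\,Q_{3,2}(a_0,a_0)\,.
\end{aligned}
\end{equation}
Under \eqref{group}, the forms $\dd x,\dd y_0,\dd t_0$ are multiplied by the same constants as the functions $x,k,h$, respectively. Hence $\nabla$ is invariant.

\begin{prop}\label{connection}
The connection \eqref{conn0} has the following properties.\\
\textsf{1)} It extends analytically to $\widetilde N$, and its curvature vanishes along $\{x=0\}$.\\
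\textsf{2)} Its curvature is non-zero at every point of $\widetilde N^\circ$.\\
\textsf{3)} The volume form $\nu$ is parallel.
\end{prop}
\begin{proof}
Let us express $\nabla$ in the chart $\Omega_1$. For $f=x^{-l}\bar x^{-m}$ we have $\dd f=-f(l\alpha+m\bar\alpha)$. Since $\nabla\alpha=B-\alpha^2$, it follows that
\[
\nabla\dd f=f\big(Q_{l,m}(\alpha,\alpha)-lB-m\bar B\big)\,.
\]
We insert $\alpha=a_0+a_1$. By \eqref{BC} and the definition of $D$ we obtain
\begin{align*}
\nabla\dd h&=h\big(Q_{3,2}(a_0,a_0)+Q_{3,2}(a_1,a_1)\big)\,,\\
\nabla\dd k&=k\big(Q_{1,1}(a_0,a_0)+D+Q_{1,1}(a_1,a_1)\big)\,.
\end{align*}
Together with \eqref{transition} and \eqref{conn0}, this yields
\begin{equation}\label{conn1}
\begin{aligned}
\nabla\dd x&=xB\,,&\qquad\nabla\dd y_1&=-k\,Q_{1,1}(a_1,a_1)-kD\,,\\
\nabla\dd s&=0\,,&\nabla\dd t_1&=-h\,Q_{3,2}(a_1,a_1)\,.
\end{aligned}
\end{equation}
Apply Lemma \ref{orders} to \eqref{conn0} with $j=0$, and to \eqref{conn1} with $j=1$. In both charts the Christoffel symbols are polynomials which vanish along $\{x=0\}$ together with their first derivatives. This proves the first assertion.

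For the second one we work in $\Omega_0$, write $t=t_0$, and use the complex coordinate fields $\partial_x$ and $\partial_t$. Since $3a_0+2\bar a_0=-\tau_0$, we have
\[
\nabla\dd t=h\,(\tau_0^2+3a_0^2+2\bar a_0^2)\,.
\]
This tensor and its conjugate involve only $\dd t$ and $\dd\bar t$, and
\[
(\nabla\dd t)(\partial_t,\partial_t)=\big(1+\tfrac{27}{25}+\tfrac{8}{25}\big)h^{-1}=\tfrac{12}5\,x^3\bar x^2\,.
\]
We now use the identity $\dd t(\nabla_YW)=Y(\dd t(W))-(\nabla\dd t)(Y,W)$ and its conjugate. They show that $\nabla_{\partial_x}\partial_t$ is annihilated by $\dd t$ and $\dd\bar t$, and therefore that $\dd t(\nabla_{\partial_t}\nabla_{\partial_x}\partial_t)=0$. Consequently
\[
\dd t\big(R(\partial_x,\partial_t)\partial_t\big)=\partial_x\big(\dd t(\nabla_{\partial_t}\partial_t)\big)=-\tfrac{36}5\,|x|^4\,,
\]
which is non-zero on $\widetilde N^\circ$.

Finally, write $\nabla\nu=\vartheta\otimes\nu$. The real $1$-form $\vartheta$ is analytic on $\widetilde N$ and invariant on $\widetilde N^\circ$. Up to sign it is the trace of the Christoffel symbols, so by \eqref{conn0} it involves neither $\dd y_0$ nor $\dd s$. As $G$ is transitive on $V^\circ$, it is a constant linear combination of $\alpha,\bar\alpha,\tau_0,\bar\tau_0$. Regularity in $\Omega_0$ forces $\vartheta=c\tau_0+\bar c\bar\tau_0$ for some $c\in\C$. By \eqref{tau}, regularity in $\Omega_1$ then forces $3c+2\bar c=0$. Thus $c=0$ and $\vartheta=0$.
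\end{proof}

The pair $(\nabla,\nu)$ is preserved by $\Lambda$ and $\gamma$, so it descends to $\widehat N$ and to $N$. We arrive at our first result.

\begin{theorem}\label{sixdim}
The pair $(\nabla,\nu)$ is a quasihomogeneous equiaffine structure on the compact $6$-manifold $N$, with singular set $S$. Compact manifolds with quasihomogeneous equiaffine structures exist in every dimension $n\geq6$.
\end{theorem}
\begin{proof}
Any two points of $\widetilde N^\circ\subset V^\circ$ are related by an element of $G$. Its restriction to a small neighbourhood is a local automorphism. So the dense open set $N\setminus S$ lies in one orbit. By Proposition \ref{connection} it is exactly the set where $R\neq0$, hence it is a full orbit. For $n>6$, the same argument applies to the product of $N$ with a flat torus.
\end{proof}

\begin{rem}
Each chart carries the invariant vector field $x\partial_x+\bar x\partial_{\bar x}$, which has divergence $2$. These two fields are different on the overlap, and each has a pole along $\{x=0\}$ in the other chart. This is how $N$ escapes the obstruction of Example \ref{noncompact}.
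\end{rem}

\section{Pseudo-Riemannian metrics and the cotangent bundle}\label{doubling}

For a real vector space $U$, the natural pairing defines a metric of neutral signature on $U\times U^*$, which is preserved by every automorphism of $U$. On a manifold $L$, a connection splits the tangent spaces of $T^*L$ as $T_oL\times T_o^*L$, and the pairing becomes the Riemann extension \cite{PW}. Local automorphisms of the connection lift to local isometries, as in the quaternionic setting of \cite[Section 5]{CGW}.

One would like to divide the fibres of $T^*L$ by a parallel lattice, but such a lattice exists only if the connection is flat. Instead, we enlarge the fibres until they become a group which has a cocompact lattice. This adds several copies of $TL$ and $T^*L$ to the tangent bundle, and we choose their numbers so that they can still be paired.

\subsection{A functor with compact fibres}
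For $m\geq2$, let $K_m=\Sl(m,\R)\ltimes\Mat_m(\R)$ be the connected Lie group with product
\[
(A,Z)(A',Z')=(AA',\ Z+AZ')\,.
\]
By Lemma \ref{lattice} it contains a discrete cocompact subgroup $\Gamma_m$, which we fix.

Let $E\to L$ be a vector bundle of rank $m$, with a connection $\nabla$ and a parallel volume form on the fibres. Let $\pi:P(E)\to L$ be the bundle whose fibre over $o$ consists of the pairs $(e,w)$ of linear maps $\R^m\to E_o$ such that $e$ is a volume preserving isomorphism. This is a principal $K_m$-bundle for the action
\[
(e,w)\cdot(A,Z)=(eA,\ w+eZ)\,.
\]
We view $e$ and $w$ as tautological sections of $\pi^*\Hom(\R^m,E)$, and differentiate them with the pullback connection. This gives the $1$-forms
\[
\theta:=(\nabla e)e^{-1}\,,\qquad \varphi:=\nabla w-\theta w
\]
on $P(E)$. Since the volume form is parallel, $\theta$ takes values in the bundle $\pi^*\fr{sl}(E)$ of trace-free endomorphisms. The form $\varphi$ has $m$ columns, each with values in $\pi^*E$.

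\begin{lem}\label{frames}
The forms $\theta$ and $\varphi$ are $K_m$-invariant, and
\[
(\dd\pi,\theta,\varphi):TP(E)\longrightarrow\pi^*\big(TL\oplus\fr{sl}(E)\oplus E^{\oplus m}\big)
\]
is an isomorphism of vector bundles.
\end{lem}
\begin{proof}
The pullback of $\theta$ by $(A,Z)$ is $(\nabla e)A\,A^{-1}e^{-1}=\theta$. The pullback of $\varphi$ is
\[
\nabla w+(\nabla e)Z-\theta w-\theta eZ=\varphi\,.
\]
On the vertical vector generated by $(\dot A,\dot Z)\in\fr{sl}(m,\R)\oplus\Mat_m(\R)$, the two forms take the values $e\dot Ae^{-1}$ and $e\dot Z-e\dot Ae^{-1}w$. Hence $(\theta,\varphi)$ is an isomorphism on the kernel of $\dd\pi$, which proves the second claim.
\end{proof}

\begin{theorem}\label{functor}
Let $n\geq2$. To every $n$-dimensional equiaffine manifold $L$ one can assign a fibre bundle $\pi:X(L)\to L$ with compact connected fibres, and a pseudo-Riemannian metric $g$ on $X(L)$, such that the following holds.\\
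\textsf{1)} Every isomorphism $L\to L'$ of equiaffine manifolds lifts to an isometry $X(L)\to X(L')$, compatibly with compositions.\\
\textsf{2)} Let $f$ be a local automorphism of $L$, and let $o,o'\in X(L)$ satisfy $f(\pi(o))=\pi(o')$. Then there is a local isometry $F$ with $F(o)=o'$ and $\pi\circ F=f\circ\pi$.\\
\textsf{3)} The dimension of $X(L)$ is $4n^2+5n$. For $n=6$, the signature can be chosen to be $(p,174-p)$ for any $p$ with $78\leq p\leq96$.
\end{theorem}
\begin{proof}
The bundles $E_1=TL$ and $E_2=T^*L\oplus\R$ have ranks $n$ and $n+1$. Both inherit connections and parallel volume forms, where the summand $\R$ carries the trivial connection. Set
\[
P:=P(E_1)\times_LP(E_2)\,,\qquad X(L):=P/(\Gamma_n\times\Gamma_{n+1})\,.
\]
The space $P$ is a principal bundle with group $K=K_n\times K_{n+1}$. Thus $P\to X(L)$ is a covering, and $X(L)$ is a fibre bundle over $L$ with compact connected fibre $K/(\Gamma_n\times\Gamma_{n+1})$.

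Let $\theta_i,\varphi_i$ be the forms on $P$ which come from $P(E_i)$. Denote the columns of $\varphi_1$ by $\sigma_1,\dots,\sigma_n$, and put $\sigma_0:=\dd\pi$. These are $n+1$ forms with values in $TL$. Denote the columns of $\varphi_2$ by $(\zeta_0,\kappa_0),\dots,(\zeta_n,\kappa_n)$, where $\zeta_i$ has values in $T^*L$ and $\kappa_i$ in $\R$. By Lemma \ref{frames}, all these forms together identify $TP$ with the pullback of
\[
(TL\oplus T^*L)^{\oplus(n+1)}\oplus\R^{n+1}\oplus\fr{sl}(E_1)\oplus\fr{sl}(E_2)\,.
\]
Therefore, for any fixed signs $\varepsilon_0,\dots,\varepsilon_n,\delta_1,\delta_2$, the tensor
\begin{equation}\label{metric}
g:=2\sum_{i=0}^n\langle\zeta_i,\sigma_i\rangle+\sum_{i=0}^n\varepsilon_i\kappa_i^2+\delta_1\Tr(\theta_1^2)+\delta_2\Tr(\theta_2^2)
\end{equation}
is a $K$-invariant pseudo-Riemannian metric on $P$. Here $\langle\cdot,\cdot\rangle$ is the natural pairing. By invariance, $g$ descends to $X(L)$.

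An isomorphism $f$ between open subsets of equiaffine manifolds induces isomorphisms of the bundles $E_i$ which preserve their connections and volume forms, and also the pairing. So $f$ has a canonical $K$-equivariant lift $P(f)$, and this lift preserves \eqref{metric}. This gives the first assertion. For the second one, choose points of $P$ over $o$ and $o'$. Since $K$ is transitive on the fibres, the composition of $P(f)$ with a suitable element of $K$ maps the first point to the second. This composition is an isometry covering $f$. Its restriction to a small neighbourhood descends to the required map $F$.

Finally, $\dim K_m=2m^2-1$, which gives the stated dimension. Let $n=6$. The first sum in \eqref{metric} has signature $(42,42)$. The trace forms of $\fr{sl}(6,\R)$ and $\fr{sl}(7,\R)$ have signatures $(20,15)$ and $(27,21)$. According to the signs $\delta_1,\delta_2$, these three terms have $78$, $83$, $84$ or $89$ positive directions in total. The second sum adds any number from $0$ to $7$, so every value from $78$ to $96$ occurs.
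\end{proof}

\subsection{Compact quasihomogeneous metrics}
Theorems \ref{sixdim} and \ref{functor} show that the compact manifold $X(N)$ has a dense open orbit. Its metric could, however, have more local isometries than those coming from $N$. To make sure that the singular set survives, we take one more copy of $U\times U^*$, and deform its pairing by a symmetric tensor which vanishes over $S$.

\begin{theorem}\label{main}
Let $p,q$ be integers with $\min(p,q)\geq81$ and $p+q\geq180$. Then there is a compact manifold $M$ with a quasihomogeneous real analytic pseudo-Riemannian metric of signature $(p,q)$. The singular set is the union of two disjoint compact submanifolds of codimension two.
\end{theorem}
\begin{proof}
The assumptions give $\max(81,180-q)\leq\min(99,p)$. Choose an integer $p_0$ between these two numbers, and put $q_0=180-p_0$. Let $T$ be a flat torus of signature $(p-p_0,q-q_0)$, possibly a point. Apply Theorem \ref{functor} to the infinite cyclic covering $\widehat N$ of $N$. We obtain a manifold $\widehat X=X(\widehat N)$ with a metric $g$ of signature $(p_0-3,q_0-3)$, on which $\gamma$ acts as an isometry. The function $x$ is well defined on $\widehat N$, hence on $\widehat X$. We set
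\[
H:=|x|^{20}\,,\qquad\text{so that}\qquad H\circ\gamma=\lambda^2H\,.
\]

Let $U=\C\times\R$, viewed as a real vector space with the lattice $\Lambda$ of Section \ref{manifold}. Let $\Lambda^*\subset U^*$ be the dual lattice. We write $(z,v)$ for points of $U$ and $(z^*,u)$ for points of $U^*$. Consider the manifold and the metric
\begin{gather*}
\widehat M:=\widehat X\times(U/\Lambda)\times(U^*/\Lambda^*)\times T\,,\\
\hat g:=g+2\,\dd u\,\dd v+H\,\dd u^2+2\langle\dd z^*,\dd z\rangle+g_T\,.
\end{gather*}
The signature of $\hat g$ is $(p,q)$. Let $\gamma$ act on $U$ by $(z,v)\mapsto(\beta z,\lambda v)$, on $U^*$ by the inverse transpose, and trivially on $T$. This preserves both lattices and the pairing, and multiplies $u$ by $\lambda^{-1}$. So $\gamma$ preserves $\hat g$. By Proposition \ref{compact}, the quotient $M:=\widehat M/\langle\gamma\rangle$ is a fibre bundle over $N$ with compact connected fibres. In particular, $M$ is a compact manifold. The preimage $\Sigma\subset M$ of $S$ consists of two disjoint compact submanifolds of codimension two. It remains to prove that $M\setminus\Sigma$ is an orbit.

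We first show that it lies in one orbit. Let $o,o'$ be points of $\widehat X^\circ:=\{x\neq0\}\subset\widehat X$. Their images in $\widehat N$ are related by a local automorphism of the form \eqref{group}. By Theorem \ref{functor} there is a local isometry $F$ of $\widehat X$ with
\begin{equation}\label{scale}
F(o)=o'\,,\qquad H\circ F=|c|^{20}H\,.
\end{equation}
Combine $F$ with the map $(u,v)\mapsto(|c|^{-10}u,|c|^{10}v)$ in local coordinates, and with arbitrary translations of the three tori. The result is a local isometry of $\hat g$. Any two points of $\widehat M$ with $x\neq0$ are related by such a map.

Next we compare nullities. By \eqref{scale}, the function $\nul_g$ has a constant value $d$ on $\widehat X^\circ$. This set is dense, so $\nul_g\geq d$ on all of $\widehat X$. Again by \eqref{scale}, the tensor $\Hess H$ vanishes either everywhere or nowhere on $\widehat X^\circ$. In the first case $\dd H$ would be parallel on $\widehat X$. This is impossible, because $\dd H$ vanishes along $\{x=0\}$ but not identically. Hence $\Hess H$ vanishes nowhere on $\widehat X^\circ$. On the other hand, $H$ vanishes to order $20$ along $\{x=0\}$, so $\Hess H=0$ there.

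Locally, $\hat g$ is the product of $g_H$ with a flat metric of dimension $d'=4+\dim T$. Thus Lemma \ref{nullity} gives
\[
\nul_{\hat g}\leq d+d'+1\ \text{ on } M\setminus\Sigma\,,\qquad \nul_{\hat g}\geq d+d'+2\ \text{ on }\Sigma\,.
\]
So no local isometry maps a point of $M\setminus\Sigma$ into $\Sigma$, and $M\setminus\Sigma$ is an orbit.
\end{proof}

\begin{rem}
The nullity depends only on the curvature tensor at one point. Hence these metrics are not even curvature homogeneous, and their Levi-Civita connections are not locally homogeneous. All their scalar polynomial curvature invariants are nevertheless constant, since they are constant on the dense orbit.
\end{rem}

\section{Related questions and open problems}\label{open}

According to \cite{Du3}, Fisher conjectured that a rigid $G$-structure on a compact manifold is locally homogeneous if its group of global automorphisms has a dense orbit. For analytic torsion-free connections on surfaces this is proved in \cite{DG}. Theorem \ref{main} shows that, for metrics, global automorphisms cannot be replaced by local ones in this statement. The next example shows that, for connections in higher dimensions, the statement needs a further hypothesis, such as an invariant volume form. It uses a resonant contraction, as Frances did for conformal structures in \cite{Fr1}. It is elementary and may be known to experts.

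\begin{example}
Consider the torsion-free connection on $\R^4\setminus\{0\}$ whose only non-zero Christoffel symbol is given by $\nabla_{\partial_2}\partial_2=x_1^2\,\partial_3$. It is preserved by the linear maps
\[
(x_1,x_2,x_3,x_4)\longmapsto(ax_1,\ bx_2,\ a^2b^2x_3+cx_4,\ dx_4)\,,\qquad abd\neq0\,.
\]
They form a group which is transitive on $\{x_1x_2x_4\neq0\}$, and the element $\mathrm{diag}(2,2,16,16)$ is central in it. Dividing by this element, we get a connection on $S^3\times S^1$ whose automorphism group has a dense open orbit. The curvature is determined by $R(\partial_1,\partial_2)\partial_2=2x_1\partial_3$. It vanishes exactly where $x_1=0$, so the connection is not locally homogeneous.
\end{example}

The following problems are not addressed by our construction.
\begin{itemize}
\item[${\sf I)}$] Decide whether a compact pseudo-Riemannian manifold is locally homogeneous whenever its group of global isometries has a dense orbit.
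\item[${\sf II)}$] Determine all signatures in which compact quasihomogeneous metrics exist. Most of the dimension in Theorem \ref{main} comes from the fibres in Theorem \ref{functor}.
\item[${\sf III)}$] Find the smallest dimension of a compact manifold with a quasihomogeneous equiaffine structure. Can the singular set be a hypersurface?
\item[${\sf IV)}$] Decide whether a compact quasihomogeneous metric can be Einstein, or geodesically complete.
\end{itemize}

\appendix

\section{Cocompact lattices in $\Sl(m,\R)\ltimes\Mat_m(\R)$}

The next lemma is a consequence of a classical compactness theorem for unit groups of division algebras, see for instance \cite{Mo}. We include the standard argument by Minkowski's theorem.

\begin{lem}\label{lattice}
For every $m\geq2$, the group $K_m$ has a discrete cocompact subgroup.
\end{lem}
\begin{proof}
By the Albert--Brauer--Hasse--Noether theory \cite[Chapter 18]{Pi}, there is a central division algebra $\mc D$ over $\Q$ with $\mc D\otimes_\Q\R\cong\Mat_m(\R)$. For example, one can prescribe the local invariants $1/m$ at the prime $2$, $-1/m$ at the prime $3$, and $0$ at all other places. Let $\mc O\subset\mc D$ be an order. It is a subring of $\Mat_m(\R)$ and a lattice in it. On $\mc D$ the determinant is the reduced norm, so $\det Z$ is a non-zero integer for every non-zero $Z\in\mc O$. The left ideal $\mc OZ$ has index $|\det Z|^m$ in $\mc O$. In particular, the elements of $\mc O^1:=\mc O\cap\Sl(m,\R)$ are units, and $\mc O^1$ is a discrete subgroup of $\Sl(m,\R)$.

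Choose a closed ball $\mc C\subset\Mat_m(\R)$ centred at $0$, whose volume exceeds $2^{m^2}$ times the covolume of $\mc O$. Let $b$ be the maximum of $|\det|$ on $\mc C$. For $Z\in\mc O$ with $0<|\det Z|\leq b$, there are only finitely many possibilities for the pair $(\mc OZ,\det Z)$. Hence all such $Z$ lie in a finite union $\mc O^1Z_1\cup\dots\cup\mc O^1Z_l$.

Now let $A\in\Sl(m,\R)$. The lattice $A\mc O$ has the same covolume as $\mc O$. By Minkowski's theorem there is a non-zero $Z\in\mc O$ with $AZ\in\mc C$, and then $|\det Z|\leq b$. Write $Z=\eta Z_i$ with $\eta\in\mc O^1$. Then $A\eta$ lies in the compact set $\mc CZ_i^{-1}\cap\Sl(m,\R)$. So $\Sl(m,\R)/\mc O^1$ is compact.

Finally, $\Gamma_m:=\mc O^1\ltimes\mc O$ is a discrete subgroup of $K_m$. The quotient $K_m/\Gamma_m$ is a torus bundle over $\Sl(m,\R)/\mc O^1$, and is therefore compact.
\end{proof}

\begin{thebibliography}{CGW}

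\bibitem[BFL]{BFL} Y.~Benoist, P.~Foulon and F.~Labourie, \textit{Flots d'Anosov \`a distributions stable et instable diff\'erentiables}, J. Amer. Math. Soc. \textbf{5} (1992), 33--74.

\bibitem[CM]{CM} A.~\v{C}ap and T.~Mettler, \textit{Geometric theory of Weyl structures}, Commun. Contemp. Math. \textbf{25} (2023).

\bibitem[CGW]{CGW} I.~Chrysikos, J.~Gregorovi\v{c} and H.~Winther, \textit{Differential geometry of $\mathsf{SO}^*(2n)$-type structures -- Integrability}, arXiv preprint (2021).

\bibitem[DAG]{DAG} G.~D'Ambra and M.~Gromov, \textit{Lectures on transformation groups: geometry and dynamics}, Surveys in Differential Geometry \textbf{1} (1991), 19--111.

\bibitem[Du1]{Du1} S.~Dumitrescu, \textit{Homog\'en\'eit\'e locale pour les m\'etriques riemanniennes holomorphes en dimension $3$}, Ann. Inst. Fourier \textbf{57} (2007), 739--773.

\bibitem[Du2]{Du2} S.~Dumitrescu, \textit{Dynamique du pseudo-groupe des isom\'etries locales sur une vari\'et\'e lorentzienne analytique de dimension $3$}, Ergodic Theory Dynam. Systems \textbf{28} (2008), 1091--1116.

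\bibitem[Du3]{Du3} S.~Dumitrescu, \textit{An invitation to quasihomogeneous rigid geometric structures}, in: Bridging Algebra, Geometry, and Topology, Springer Proc. Math. Stat. \textbf{96}, Springer, 2014.

\bibitem[DG]{DG} S.~Dumitrescu and A.~Guillot, \textit{Quasihomogeneous analytic affine connections on surfaces}, J. Topol. Anal. \textbf{5} (2013), 491--532.

\bibitem[DM]{DM} S.~Dumitrescu and K.~Melnick, \textit{Quasihomogeneous three-dimensional real-analytic Lorentz metrics do not exist}, Geom. Dedicata \textbf{179} (2015), 229--253.

\bibitem[Fr1]{Fr1} C.~Frances, \textit{About pseudo-Riemannian Lichnerowicz conjecture}, Transform. Groups \textbf{20} (2015), 1015--1022.

\bibitem[Fr2]{Fr2} C.~Frances, \textit{Variations on Gromov's open-dense orbit theorem}, Bull. Soc. Math. France \textbf{146} (2018), 713--744; arXiv:1605.05755.

\bibitem[Gr]{Gr} M.~Gromov, \textit{Rigid transformations groups}, in: G\'eom\'etrie diff\'erentielle (Paris, 1986), Travaux en Cours \textbf{33}, Hermann, 1988, 65--139.

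\bibitem[In]{In} M.~Inoue, \textit{On surfaces of class $\mathrm{VII}_0$}, Invent. Math. \textbf{24} (1974), 269--310.

\bibitem[Mo]{Mo} D.~W.~Morris, \textit{Introduction to Arithmetic Groups}, Deductive Press, 2015.

\bibitem[PW]{PW} E.~M.~Patterson and A.~G.~Walker, \textit{Riemann extensions}, Quart. J. Math. Oxford (2) \textbf{3} (1952), 19--28.

\bibitem[Pi]{Pi} R.~S.~Pierce, \textit{Associative Algebras}, Graduate Texts in Mathematics \textbf{88}, Springer, 1982.

\end{thebibliography}

\end{document}
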